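\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Nm}{\mathrm N}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\title{Subconvexity for Dedekind zeta functions under the Ramanujan conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $d$ and absolute discriminant $D$. Assuming the Ramanujan conjecture for unramified cusp forms on $PGL(2)$ over $K$, we prove the subconvex bound
\begin{align*}
\zeta_K\left(\tfrac12+i\tau\right)\ll_{d,\tau}D^{1/4-\delta}
\end{align*}
with $\delta=\delta(d)>0$. Nothing is assumed about the Galois group, the splitting of small primes, or the zeros of any $L$-function.
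\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d\geq2$, and let $D$ be the absolute value of its discriminant. The convexity bound for its zeta function reads
\begin{align*}
\zeta_K\left(\tfrac12+i\tau\right)\ll_{d,\tau,\eps}D^{1/4+\eps}.
\end{align*}
It is a well known problem to lower the exponent $1/4$ when $d$ is fixed. Such a bound appears as a hypothesis in the work of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} on periodic torus orbits. (The qualitative equidistribution of packets of these orbits in prime degree has recently been announced in \cite{OA}.) For abelian fields the problem was solved by Burgess \cite{Bu}. For cubic fields, and for abelian, dihedral or cubic extensions of a fixed field, it follows from the bounds of \cite{DFI3}, \cite{BHM} and \cite{MV}. In each of these cases $\zeta_K$ factors into automorphic $L$-functions of degree at most two over a fixed field. We know of no power saving which covers all fields of some degree $d\geq4$.\\

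In this paper we reduce the problem, in every degree, to the Ramanujan conjecture for $GL(2)$. We say that $K$ satisfies $\mathrm R(\theta)$ if every cuspidal automorphic representation $\pi$ of $PGL(2,\A_K)$ which is spherical at all places has normalized Hecke eigenvalues
\begin{align*}
|\lambda_\pi(\p)|\leq 2(\Nm\p)^{\theta}
\end{align*}
at all primes $\p$. The Ramanujan conjecture predicts $\mathrm R(0)$.

\begin{theorem}\label{thm1}
For every $d\geq2$ there is $\theta=\theta(d)>0$ with the following property. If $K$ has degree $d$ and satisfies $\mathrm R(\theta)$, then for every real $\tau$ we have
\begin{align}\label{main}
\zeta_K\left(\tfrac12+i\tau\right)\ll_{d,\tau}D^{1/4-\theta/8}.
\end{align}
\end{theorem}

The theorem is conditional. Blomer and Brumley \cite{BB} proved $\mathrm R(7/64)$ for all $K$, but our $\theta(d)$ is much smaller than $7/64$, and we have not been able to remove the hypothesis. It is needed only at primes of norm at most $2^dD^{1/(100d)}$.

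Of course \eqref{main} also follows from the Riemann Hypothesis for $\zeta_K$, and Lemke Oliver, Thorner and Zaman \cite{LTZ} have used zero density estimates to treat most of the fields in various families. For a wide class of individual $L$-functions, a weak Ramanujan hypothesis is known to give a logarithmic saving (Soundararajan \cite{So}). The point of Theorem~\ref{thm1} is that a bound for Hecke eigenvalues gives a power saving for each individual field. As a consequence we can count ideals below the Minkowski bound. Let $\kappa$ be the residue of $\zeta_K$ at $1$.

\begin{theorem}\label{thm2}
Let $K$ and $\theta$ be as in Theorem~\ref{thm1}. For $x\geq1$ we have
\begin{align*}
\sum_{\mathfrak a}\exp\Bigl(-\frac14\log^2\frac{\Nm\mathfrak a}{x}\Bigr)=2e\sqrt\pi\,\kappa x+O_d\left(x^{1/2}D^{1/4-\theta/4}\right),
\end{align*}
where $\mathfrak a$ runs over the non-zero integral ideals.
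\end{theorem}

By the Brauer--Siegel theorem this is an asymptotic formula for $x\geq D^{1/2-\theta/4}$.\\

We work on $PGL(2)$ over the varying field $K$. Several ingredients are borrowed. We reach the zeta function through a triple product of Eisenstein series, as in Zagier \cite{Za} and Michel and Venkatesh \cite{MV}. The average over auxiliary primes is a form of amplification \cite{DFI1}. Waves on the Hecke tree were used against localization by Brooks and Lindenstrauss \cite{BrL}. The principle that Hecke returns to a small set lie in a proper subalgebra comes from Bourgain and Lindenstrauss \cite{BoL} and Silberman and Venkatesh \cite{SV}.

The difficulty in our situation is the one met in \cite{DFI2}: the field may have very few small primes. Only about $P^{1/d}$ primes of norm at most $P$ are guaranteed, and all of them may be principal. Our argument works with an arbitrarily small positive power of $P$ as the number of primes. The main new step is to lift the large values of the Eisenstein series to a covering of very large level without essentially increasing their volume.

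\section{Idea of the proof}

This section is only a sketch, and we ignore small powers of $D$. Let $X$ be the spherical quotient for $PGL(2)$ over $K$, with its probability measure $\mu$. We normalize the Eisenstein series $E_\nu$ to have mean square about $D^{-1/2}$, and we form the wave packets $F_Z=\int E_\nu h(\nu)Z^{-\nu}\mathrm d\nu$. Unfolding gives
\begin{align*}
\int_XE_0^2F_1\,\mathrm d\mu\approx D^{-3/2}\int_{-1}^1|\zeta_K(\tfrac12+i\tau)|^4\,\mathrm d\tau,
\end{align*}
and the cusp contributes little to the left hand side. So if the convexity bound were sharp, there would be a set $S_0$ away from the cusp on which $F_1$ is abnormally large. In the model case $|F_1|\approx1$ on $S_0$ and $\mu(S_0)\approx D^{-1/2}$.

Now $F_Z$ is dominated by a counting function of rational points on the projective line. This leads to the bound $D^{-1/2}Z^{-1/2}$ for the integral of $|F_Z|^3$ away from the cusp. For primes $\p,\q$ of norm about $P$, the Hecke relation expresses $F_1$ as the average of $PF_{P^2}$ over the $\p\q$-neighbours. Hence these neighbours of $S_0$ fall into a set $S_2$ of measure $P^2\mu(S_0)$, \emph{which does not depend on $\p$ and $\q$}. In between there is a set $S_1$ of measure $P\mu(S_0)$.

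By the Ramanujan bound, a typical point of $S_i$ has a bounded number of $\q$-neighbours in $S_{i-1}$. Call them its parents. The direction of a $\q$-parent is inherited when we move from $S_1$ to $S_2$ at another prime. We record these directions at a large number of primes $\q_1,\dots,\q_J$. This lifts $S_1$ and $S_2$ to the covering of level $\q_1\cdots\q_J$, with the same volumes and the same number of edges.

There are about $P^k$ walks of length $2k$ which start at a given point and alternate between the lifted sets. The volumes are $D^{O(1)}$, so $P^kD^{-O(1)}$ of the walks end close to each other. This produces as many elements of $PGL(2,K)$, which are triangular modulo $\q_1\cdots\q_J$ and have height $P^{O(k)}$. If $J$ is large compared with $k$, they lie in a torus or in a Borel subgroup. A torus has too few such elements. In the Borel case the walks follow horospheres, on which $S_2$ is sparse by Parseval's identity. For large $k$ this is a contradiction.

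\section{The set up}\label{setup}

Implied constants depend only on $d$ and $\eps$, and $D$ is large. We will prove that if $\theta$ is small enough in terms of $d$, then $\mathrm R(\theta)$ implies
\begin{align}\label{moment}
\mathcal M:=\int_{\mathbb R}|\zeta_K(\tfrac12+i\tau)|^4\,\tau^2e^{-2\tau^2}\,\mathrm d\tau\leq D^{1-\theta}.
\end{align}
The standard facts about reduction theory and Eisenstein series which we use can be found in \cite{GJ}.\\

Let $G=PGL(2)$, let $B$ be the upper triangular subgroup, and let $\mathbf K$ be the standard maximal compact subgroup of $G(\A)$, where $\A=\A_K$. A point $x$ of $\mathcal H=G(\A)/\mathbf K$ has a coordinate $x_\infty$ in a product of hyperbolic spaces, and a coordinate $x_\p$ in the $(\Nm\p+1)$-regular tree for each prime $\p$. The quotient $X=G(K)\backslash\mathcal H$ has hyperbolic volume $\asymp D^{3/2}$. Let $\mu$ be the normalized probability measure on $X$. Norms and inner products refer to $\mu$, and subsets of $X$ are identified with invariant subsets of $\mathcal H$.

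Let $U(x,r)$ be the set of points with the same finite coordinates as $x$ and with archimedean coordinate within distance $r$ of $x_\infty$. For a function $f$ and a set $S$ we put
\begin{align*}
f^+(x)=\sup_{U(x,2)}|f|,\qquad S^+=\bigcup_{x\in S}U(x,2).
\end{align*}
If $\beta$ is a vertex adjacent to $x_\p$, then $x[\beta]$ is the point obtained on replacing $x_\p$ by $\beta$. We call it a $\p$-neighbour of $x$. For squarefree $\cc$ we get the $\cc$-neighbours by taking one such step at each $\p\mid\cc$. The average over the $\cc$-neighbours is a self-adjoint operator $M_\cc$, and these operators commute.

Write $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $a(t)=\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)$. For $x=n(u)a(t)\mathbf K$ let $y(x)=|t|$ be the idelic norm of $t$. This is invariant under $B(K)$. Exactly one $\p$-neighbour of $x$ has $y$ multiplied by $\Nm\p$, and the others have $y$ divided by $\Nm\p$. We speak of steps up and steps down. Put
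\begin{align*}
\hgt(x)=\max_{\gamma\in G(K)}y(\gamma x),\qquad X_Y=\{x\in X:\hgt(x)<Y\}.
\end{align*}
Minkowski's theorem gives $\hgt(x)\gg D^{-1}$. Also $y(x)y(\gamma x)\leq1$ for $\gamma\notin B(K)$.\\

For an idele $t$, consider the box of adeles $z$ with $|z_v|\leq|t_v|$ at finite places and $|z_v|\ll|t_v|$ at infinite places. Then
\begin{align}\label{box}
\text{any translate of this box contains $O(1+|t|)$ elements of $K$.}
\end{align}
Indeed we can cut its archimedean part into $O(1+|t|)$ pieces, each of which contains at most one element by the product formula.

Suppose $\hgt(x)\leq D$, and take a representative $x=n(u)a(t)\mathbf K$ with $D^{-1}\ll|t|\leq D$. We count the $\gamma\in G(K)$ with $\gamma x\in U(x,2)$, using the adjoint representation. The $(i,j)$ entry of the $3\times3$ matrix $\mathrm{Ad}(n(u)^{-1}\gamma n(u))$ lies in the box attached to $t^{j-i}$. It equals $(\mathrm{Ad}\,\gamma)_{ij}$ plus a linear form in the other entries $(\mathrm{Ad}\,\gamma)_{i'j'}$ with $i'\geq i$, $j'\leq j$. Choosing the nine entries one at a time, we see from \eqref{box} that there are $O(D^{18})$ such $\gamma$. Hence for a function $f$ on $X$ we have
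\begin{align}\label{ball}
\int_{U(x,1)}|f|^2\,\mathrm{dvol}\ll D^{20}\|f\|_2^2\qquad(\hgt(x)\leq D).
\end{align}
In particular the image of $U(x,1/2)$ has measure $\gg D^{-20}$. Taking a maximal family of disjoint images, we find that
\begin{align}\label{cover}
\text{$X_1$ is covered by the images of $O(D^{20})$ balls $U(x,1)$.}
\end{align}

Let $\xi(s)=D^{s/2}\Gamma_{\mathbb R}(s)^{r_1}\Gamma_{\mathbb C}(s)^{r_2}\zeta_K(s)$, and let $\rho\ll D^{1/2+\eps}$ be its residue at $1$. Write $[f](y)$ for the mean value of $f(n(u)a(t))$ over $u\in\A/K$ and over the idele classes $t$ with $|t|=y$. Sums over $\gamma$ will run over $B(K)\backslash G(K)$. We have the unfolding formula
\begin{align}\label{unfold}
\int_Xf(x)\sum_\gamma\psi(y(\gamma x))\,\mathrm d\mu=c_K\int_0^\infty[f](y)\,\psi(y)\,\frac{\mathrm dy}{y^2},\qquad c_K=\frac{\rho}{2\xi(2)}\ll D^{-1/2+\eps}.
\end{align}
The Eisenstein series
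\begin{align*}
E_\nu(x)=D^{-1/2}\xi(1+2\nu)\sum_\gamma y(\gamma x)^{1/2+\nu}
\end{align*}
satisfies $E_\nu=E_{-\nu}$, and its only poles are simple ones at $\nu=\pm1/2$. Its Fourier expansion is $E_\nu=\varphi_\nu(y)+E_\nu^\circ$, where
\begin{align*}
\varphi_\nu(y)&=D^{-1/2}\left(\xi(1+2\nu)y^{1/2+\nu}+\xi(1-2\nu)y^{1/2-\nu}\right),\\
E^\circ_\nu(n(u)a(t))&=D^{-1/2}\sum_{\alpha\in K^\times}W_\nu(\alpha t)\,\mathbf e(\alpha u),\\
W_\nu(t)&=c_0|t|^{1/2}\sum_{\mathfrak{ab}=t\mathfrak d}\Bigl(\frac{\Nm\mathfrak a}{\Nm\mathfrak b}\Bigr)^{\nu}\prod_{v\mid\infty}K_{d_v\nu}(2\pi d_v|t_v|).
\end{align*}
Here $\mathbf e$ is the standard character of $\A/K$, $\mathfrak d$ is the different, $\mathfrak a$ and $\mathfrak b$ are integral ideals, $d_v=[K_v:\mathbb R]$, and $|t_v|$ is the usual absolute value. The constant $c_0>0$ depends only on the signature.

Let $\Phi$ be the product of the indicator function of $\mathfrak d^{-1}\widehat{\mathcal O}$ with $\exp(-\sum_{v\mid\infty}|z_v|)$. Put $y=|t|$ and $\mathcal L=D(y+y^{-1})$. The divisor bound and the inequality $|K_{i\tau}(r)|\leq K_0(r)\ll r^{-\eps}e^{-r}$ give, uniformly for real $\tau$,
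\begin{align}\label{whit}
W_{i\tau}(\alpha t)\ll\mathcal L^\eps y^{1/2}\Phi(\alpha t).
\end{align}
We have used that $\prod_{v\mid\infty}|\alpha t_v|^{d_v}=y\Nm(\alpha t\mathfrak d)/D$. Moreover
\begin{align}\label{count}
\sum_{\alpha\in K^\times}\Phi(\alpha t)\ll\min\left\{D/y,\;D^{1/2}(1+1/y)\right\}.
\end{align}
The first bound follows from \eqref{box} when $y\leq D$. When $y>D$ we note in addition that every non-zero term has $\max_{v\mid\infty}|\alpha t_v|\geq(y/D)^{1/d}$. For the second bound we majorize the archimedean factor by a Schwartz function and apply Poisson summation. The finite factor has Fourier transform $D^{1/2}1_{\widehat{\mathcal O}}$, so by \eqref{box} the dual sum is $O(D^{1/2}y^{-1}(1+y))$. From \eqref{whit} and \eqref{count} we get
\begin{align}\label{fourier}
E^\circ_{i\tau}\ll\mathcal L^\eps(y^{1/2}+y^{-1/2}),\qquad\int_{\A/K}|E_{i\tau}^\circ(n(u)a(t))|^2\,\mathrm du\ll\mathcal L^\eps\min\Bigl\{1,\frac{1+y}{D^{1/2}}\Bigr\}.
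\end{align}
The convexity bound and the maximum principle in the strip $|\mathrm{Re}\,\nu|\leq\eps$ give
\begin{align}\label{const}
\varphi_{i\tau}(y)\ll\mathcal L^\eps y^{1/2}.
\end{align}

We now introduce the wave packets. Let $h(\nu)=-\nu^2(\nu^2-\frac14)^4e^{\nu^2}$, which is even and non-negative on the imaginary axis. For $Z\geq1$ put
\begin{align*}
F_Z=\frac1{2\pi i}\int_{(0)}E_\nu\,h(\nu)Z^{-\nu}\,\mathrm d\nu.
\end{align*}
Moving the contour to the right we meet no pole. So $F_Z(x)=\sum_\gamma\psi_Z(y(\gamma x))$, where
\begin{align*}
\psi_Z(y)=\frac1{2\pi i}\int_{(1)}D^{-1/2}\xi(1+2\nu)h(\nu)Z^{-\nu}y^{1/2+\nu}\,\mathrm d\nu.
\end{align*}
The integrand is entire, so $\psi_Z$ decays rapidly at $0$ and $\infty$. The lines $\mathrm{Re}\,\nu=0$ and $1$ give
\begin{align}\label{psi}
\psi_Z(y)\ll D^\eps y^{1/2}\min\{1,Dy/Z\}.
\end{align}
We write $F=F_1$ and $\psi=\psi_1$. The function $F$ is real, its constant term is $2\psi$, and $F^\circ=F-2\psi$ satisfies \eqref{fourier}. By \eqref{unfold} and Plancherel's formula,
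\begin{align}\label{L2}
\|F\|_2^2=2c_K\int_0^\infty\psi(y)^2\,\frac{\mathrm dy}{y^2}\ll D^{-1/2+\eps}.
\end{align}

\section{Treating the cusp}

The function $\varphi_0(y)^2$ is $y$ times a quadratic polynomial in $\log y$. The Mellin transform $\int\psi(y)y^{-s-1}\mathrm dy=D^{-1/2}\xi(2s)h(s-\frac12)$ has a triple zero at $s=0$. Therefore
\begin{align}\label{vanish}
\int_0^\infty\varphi_0(y)^2\psi(y)\,\frac{\mathrm dy}{y^2}=0.
\end{align}
For $\mathrm{Re}\,s>1$, the usual Rankin--Selberg computation gives
\begin{align*}
c_K\int_0^\infty[(E_0^\circ)^2](y)\,y^{s-2}\,\mathrm dy=\frac{c_1}{D\xi(2)}\,\frac{\xi(s)^4}{\xi(2s)},
\end{align*}
where $c_1>0$ depends only on the signature. (After Parseval's identity, the integral of $W_0(t)^2|t|^{s-1}$ over the ideles is a multiple of $\xi(s)^4/\xi(2s)$. The volume of the idele classes of norm one is a multiple of $\rho$, which cancels against $c_K$.) We combine this with \eqref{unfold} and \eqref{vanish}, and move the contour back to the imaginary axis. The pole of $\xi(\frac12+\nu)^4$ is cancelled by $h$. As $\xi$ is real on the critical line, we obtain
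\begin{align}\label{triple}
\int_XE_0^2F\,\mathrm d\mu=\frac{c_1}{2\pi D^{3/2}\xi(2)}\int_{\mathbb R}\xi(\tfrac12+i\tau)^4h(i\tau)\,\mathrm d\tau\gg D^{-3/2}\mathcal M.
\end{align}

From now on $Y=D^{-1/20}$. Let $m(x)$ be the number of cosets $\gamma$ with $y(\gamma x)\geq Y$. Then
\begin{align*}
1_{X_Y}=1-m+\max\{m-1,0\}.
\end{align*}
We first consider the term $m$. We have
\begin{align*}
[E_0^2F]=2\varphi_0^2\psi+2\psi[(E_0^\circ)^2]+2\varphi_0[E_0^\circ F^\circ]+[(E_0^\circ)^2F^\circ].
\end{align*}
By \eqref{vanish}, \eqref{const} and \eqref{psi}, the integral of the first term over $y\geq Y$, against $y^{-2}\mathrm dy$, is $O(D^\eps Y^{1/2})$. By \eqref{fourier} the other terms are
\begin{align*}
\ll\mathcal L^\eps(y^{1/2}+y^{-1/2})\min\{1,D^{-1/2}(1+y)\},
\end{align*}
and their integral is $O(D^{-1/4+\eps})$. So \eqref{unfold} gives $\int mE_0^2F\,\mathrm d\mu\ll D^{-1/2+\eps}Y^{1/2}$.

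If $m(x)\geq2$ then $Y\leq\hgt(x)\leq Y^{-1}$, and so $E_0^2F\ll D^\eps Y^{-3/2}$ at $x$. For $y(x)\geq Y$ we have $m(x)-1\leq Y^{-2}\sum_{\gamma\neq1}y(\gamma x)^2$. The last sum has constant term $\xi(3)\xi(4)^{-1}y^{-1}\ll D^{-1/2}y^{-1}$. Hence \eqref{unfold} gives $\int m(m-1)\,\mathrm d\mu\ll D^{-1+\eps}Y^{-4}$, and the term $\max\{m-1,0\}$ contributes $O(D^{-1+\eps}Y^{-11/2})$. We conclude that
\begin{align}\label{trunc}
\int_XE_0^2F\,\mathrm d\mu=\int_{X_Y}E_0^2F\,\mathrm d\mu+O\left(D^{-1/2-1/40+\eps}\right).
\end{align}

Next we bound third moments away from the cusp. Put
\begin{align*}
F_Z^\star=\sup_{Z'\geq Z}|F_{Z'}|,\qquad\mathcal E^2=\int_{\mathbb R}(E_{i\tau}^+)^2\,h(i\tau)\,\mathrm d\tau,
\end{align*}
so that $(F_Z^\star)^+\ll\mathcal E$. As $E_{i\tau}$ is a Laplace eigenfunction in $x_\infty$, we have the local bound
\begin{align}\label{local}
E^+_{i\tau}(x)^2\ll(1+|\tau|)^{O(1)}\int_{U(x,3)}|E_{i\tau}|^2\,\mathrm{dvol}.
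\end{align}
If $x=n(u)a(t)\mathbf K$, the ball consists of the points $n(u+tu')a(tt')\mathbf K$, with $(u',t')$ in a fixed archimedean compact set. So \eqref{fourier} and \eqref{const} give
\begin{align*}
[\mathcal E^2](y)+[E_0^2](y)\ll\mathcal L^\eps(y+D^{-1/2})\qquad(y\leq1).
\end{align*}
The majorant in \eqref{psi} decreases with $Z$, and it changes by a bounded factor when $y$ does. Hence
\begin{align*}
(F_Z^\star)^+(x)\ll D^\eps\sum_\gamma y(\gamma x)^{1/2}\min\{1,Dy(\gamma x)/Z\}.
\end{align*}
We use this for one factor, bound the other two by $\mathcal E$, and unfold. For $Y'\leq1$ this gives
\begin{align}\label{cubic}
\int_{X_{Y'}}\left((F_Z^\star)^+\right)^3\mathrm d\mu&\ll D^{-1/2+\eps}\int_0^{Y'}\mathcal L^\eps(y+D^{-1/2})\min\Bigl\{1,\frac{Dy}Z\Bigr\}\frac{\mathrm dy}{y^{3/2}}\\
\nonumber&\ll D^{-1/2+\eps}\left(Y'^{1/2}+Z^{-1/2}\right).
\end{align}
The functional equation gives $E_0=\frac1{\pi i}\int_{(1)}E_\nu(1-4\nu^2)e^{\nu^2}\nu^{-1}\mathrm d\nu$. This writes $E_0$ as a sum over $\gamma$, with a weight which satisfies \eqref{psi} for $Z=1$ and $y\leq1$. So the same argument shows that $\int_{X_Y}|E_0|^3\mathrm d\mu\ll D^{-1/2+\eps}$. From \eqref{triple}, \eqref{trunc} and H\"older's inequality we now get
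\begin{align}\label{reduce}
\mathcal M\ll D^{1+\eps}\Bigl(D^{1/2}\int_{X_Y}|F|^3\,\mathrm d\mu\Bigr)^{1/3}+D^{1-1/40+\eps}.
\end{align}
So far no hypothesis has been used.

\section{Applying the Hecke relation}

We fix the parameters
\begin{align*}
\eta=\frac1{100d^2},\qquad\ell=\frac{22}\eta,\qquad k=3\ell^2,\qquad J=49k.
\end{align*}
Choose a prime of $K$ above each rational prime in $[D^\eta,2D^\eta]$, and keep those with the most common residue degree. This gives a set $\mathcal P$ of primes and a number $P$ with
\begin{align*}
|\mathcal P|\gg D^{\eta}/\log D,\qquad P\leq\Nm\p\leq2^dP\quad(\p\in\mathcal P),\qquad D^\eta\leq P\leq D^{1/(100d)}.
\end{align*}
Note that $Y\leq P^{-10}$. We write $A\lesssim A'$ if $A\leq D^{C\theta}A'$ for all sufficiently large $D$, where $C$ depends only on $d$ and not on $\theta$. This notation is used a bounded number of times. We take $\theta<1/100$ so small that all the factors $D^{C\theta}$ which occur are at most $D^{\eta/10}$. From now on we assume $\mathrm R(\theta)$.

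The residual spectrum of $L^2(X)$ is spanned by the functions $\chi\circ\det$, where $\chi$ is a class group character with $\chi^2=1$. Let $h_2$ be their number, and let $\Pi$ be the projection to their span. The continuous spectrum is tempered. So if $\cc$ is a product of at most $\ell$ distinct primes from $\mathcal P$, then
\begin{align}\label{gap}
\|M_\cc(f-\Pi f)\|_2\lesssim(\Nm\cc)^{-1/2}\|f\|_2,\qquad|\Pi f|\leq h_2\|f\|_1.
\end{align}
The $2$-torsion of the class group has size $h_2\ll D^{1/2-1/(2d)+\eps}$, by \cite[Theorem 1.1]{BST} (and by genus theory if $d=2$). Call a set \emph{small} if its measure is at most $P^3D^{-1/2}$. A small set $S$ has $h_2\mu(S)\leq P^{-4}$. If $f$ is supported on such a set, then $\|\Pi f\|_2^2\leq h_2\|f\|_1^2\leq P^{-4}\|f\|_2^2$. Hence for these $f$, and for distinct $\p,\q\in\mathcal P$,
\begin{align}\label{mix}
\|M_\p f\|_2\lesssim P^{-1/2}\|f\|_2,\qquad\|M_{\p\q}f\|_2\lesssim P^{-1}\|f\|_2.
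\end{align}

Suppose that \eqref{moment} is false. Then \eqref{reduce} gives $\int_{X_Y}|F|^3\mathrm d\mu\gtrsim D^{-1/2}$. On $X_Y$ we have $|F|\leq D$, by \eqref{fourier} and the lower bound for $\hgt$. So there is a dyadic number $\Lambda$ such that
\begin{align*}
S_0=\{x\in X_Y:\Lambda\leq|F(x)|<2\Lambda\},\qquad\sigma=\mu(S_0),
\end{align*}
satisfy $\Lambda^3\sigma\gtrsim D^{-1/2}$. By \eqref{L2} we have $\Lambda^2\sigma\lesssim D^{-1/2}$. Hence $\Lambda\gtrsim1$ and $\sigma\lesssim D^{-1/2}$. As $F^+\geq\Lambda$ on $S_0^+$, the bound \eqref{cubic} with $Z=1$ gives
\begin{align}\label{S0}
\mu(S_0^+)\lesssim\sigma.
\end{align}

The Hecke operator $T_\p=(\Nm\p+1)(\Nm\p)^{-1/2}M_\p$ acts on $E_\nu$ by $\Nm\p^\nu+\Nm\p^{-\nu}$. So for distinct $\p,\q\in\mathcal P$ we have
\begin{align*}
T_\p T_\q F_{\Nm(\p\q)}=F+F_{\Nm(\p^2)}+F_{\Nm(\q^2)}+F_{\Nm(\p^2\q^2)}.
\end{align*}
Let $Y_1=4^dP^2Y$, so that all $\p\q$-neighbours of $S_0$ lie in $X_{Y_1}$. Put $H=PF^\star_{P^2}1_{X_{Y_1}}$. Then $\Lambda\ll M_{\p\q}H+H/P$ on $S_0$, while \eqref{cubic} gives
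\begin{align*}
\|H^+\|_3^3\lesssim P^2D^{-1/2}\lesssim P^2\Lambda^3\sigma.
\end{align*}
By H\"older's inequality $\int_{S_0}(H/P)\,\mathrm d\mu\lesssim P^{-1/3}\Lambda\sigma$. It follows that $\langle M_{\p\q}1_{S_0},H\rangle\geq2c\Lambda\sigma$ for some $c=c(d)>0$. We define
\begin{align*}
S_2=\{x:H(x)\geq c\Lambda\}.
\end{align*}
This set does not depend on $\p$ and $\q$, and
\begin{align}\label{S2}
\mu(S_2^+)\lesssim P^2\sigma.
\end{align}
In particular $S_0^+$ and $S_2^+$ are small. The function $f=1_{S_2}M_{\p\q}1_{S_0}$ satisfies $\langle f,H\rangle\geq c\Lambda\sigma$. So by H\"older's inequality and \eqref{mix},
\begin{align*}
(c\Lambda\sigma)^3\leq\|H\|_3^3\,\|f\|_2^2\,\|f\|_1\lesssim\Lambda^3\sigma^2\|f\|_1.
\end{align*}
We conclude that for all distinct $\p,\q\in\mathcal P$,
\begin{align}\label{edges}
\langle M_{\p\q}1_{S_0},1_{S_2}\rangle\gtrsim\sigma.
\end{align}

\section{Treating the horospheres}

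Neighbourhoods of the cusp also have the properties \eqref{S0}, \eqref{S2} and \eqref{edges}. The following property separates our sets from them. If $\cc$ is a product of $\ell$ distinct primes from $\mathcal P$, then
\begin{align}\label{thin}
M_\cc1_{S_2}(x)\ll P^{-1}\qquad\text{for every }x\in X.
\end{align}

First suppose that $\hgt(x)\leq D$. For $x'\in U(x,1)$ we have $M_\cc1_{S_2}(x)\leq M_\cc1_{S_2^+}(x')$. We average over $x'$ and apply \eqref{gap} and \eqref{ball}. As $\Nm\cc\geq D^{22}$, this gives
\begin{align*}
M_\cc1_{S_2}(x)\lesssim h_2\mu(S_2^+)+D^{10}(\Nm\cc)^{-1/2}\ll P^{-4}.
\end{align*}

Now suppose that $x=n(u)a(t)\mathbf K$ with $|t|>D$. The proportion of $\cc$-neighbours which involve a step up is at most $\ell/P$. The remaining ones are
\begin{align*}
x_b=n(u+tb)a(t\varpi)\mathbf K,\qquad b\in\widehat{\mathcal O}/\varpi\widehat{\mathcal O},
\end{align*}
where $\varpi$ is a finite idele generating $\cc$. They have $y(x_b)=y=|t|/\Nm\cc$. If $y\geq Y_1$ then none of them lies in $S_2$. So we may assume that $D^{-O(1)}\leq y<Y_1$.

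We insert the Fourier expansion in $|E_{i\tau}^\circ(x_b)|^2$ and average over $b$. Only the pairs $\alpha,\alpha'$ for which the finite part of $(\alpha-\alpha')t$ lies in $\mathfrak d^{-1}\widehat{\mathcal O}$ survive. For given $\alpha$, the sum of $\Phi(\alpha't\varpi)$ over these $\alpha'$ is $O(1+D/|t|)=O(1)$ by \eqref{box}. So by \eqref{whit} and \eqref{count} the average is
\begin{align*}
\ll D^{-1+\eps}y\sum_{\alpha\in K^\times}\Phi(\alpha t\varpi)\ll D^{-1/2+\eps}.
\end{align*}
The same holds when $x$ is moved within $U(x,3)$. By \eqref{const} and \eqref{local}, the mean of $\mathcal E(x_b)^2$ over $b$ is therefore $O(D^\eps Y_1)=O(D^\eps P^{-8})$. On $S_2$ we have $\mathcal E\gg\Lambda/P\gtrsim P^{-1}$. So the proportion of $b$ with $x_b\in S_2$ is $\lesssim P^{-6}$. This proves \eqref{thin}.

\section{Passing to a covering}

Choose $x\in S_0$ according to $\mu$, and choose $\p,\q\in\mathcal P$ uniformly and independently, discarding the case $\p=\q$. Then choose uniformly a vertex $\alpha$ adjacent to $x_\p$ and a vertex $\beta$ adjacent to $x_\q$. We call these data a \emph{square} if $z=x[\alpha][\beta]$ lies in $S_2$. By \eqref{edges} the squares have total mass at least $8\varrho\sigma$, for some $\varrho\gtrsim1$. Let $M$ be the average of the $M_\p$ over $\mathcal P$, and put
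\begin{align*}
S_1=\{w:M1_{S_2}(w)\geq\varrho\}.
\end{align*}
Every point of $S_1$ has a neighbour in $S_2$, so $S_1\subset X_1$. By \eqref{mix} and \eqref{S2} we have $\mu(S_1)\lesssim P\sigma$, so $S_1$ is small. Since $1_{S_1}\leq\varrho^{-1}M1_{S_2}$ and the operators commute, \eqref{thin} extends to
\begin{align}\label{thin2}
M_\cc1_{S_1\cup S_2}(x)\lesssim P^{-1}\qquad\text{for every }x\in X.
\end{align}

Write $\deg_\q(w,S)=(\Nm\q+1)M_\q1_S(w)$ for the number of $\q$-neighbours of $w$ in $S$. We now remove five sets of squares, each of mass at most $\varrho\sigma$.

The squares with $x[\beta]\notin S_1$ have mass at most $\varrho\sigma$ by the definition of $S_1$. The same holds for those with $x[\alpha]\notin S_1$.

Next, the squares with $\deg_\q(x[\beta],S_0^+)>R$ have mass at most
\begin{align*}
R^{-1}\max_{\q}\,(\Nm\q+1)\|M_\q1_{S_0^+}\|_2^2\lesssim\sigma/R,
\end{align*}
by \eqref{mix} and \eqref{S0}. We choose $1\leq R\lesssim1$ so that this is at most $\varrho\sigma$. The same bound holds for the squares with $\deg_\p(x[\alpha],S_0^+)>R$.

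For the remaining squares, with $\p$ and $\q$ given, the distribution of $x[\alpha]$ has density at most $(R/P)1_{S_1}$ with respect to $\mu$. So the distribution of $z$ has density at most $(R/P)M_\q1_{S_1}$. Hence those with $\deg_\q(z,S_1)>R'$ have mass at most
\begin{align*}
\frac R{PR'}\max_\q\,(\Nm\q+1)\|M_\q1_{S_1}\|_2^2\lesssim\sigma/R'.
\end{align*}
We choose $R'\lesssim1$ so that this is at most $\varrho\sigma$. The squares which are left will be called \emph{good}. They have mass at least $3\varrho\sigma$.\\

For $i=1,2$ and $w\in S_i$, let $\mathcal B_i(w,\q)$ be the set of vertices $\beta$ adjacent to $w_\q$ for which $w[\beta]\in S_{i-1}$. We redefine $\mathcal B_1(w,\q)$ to be empty if $\deg_\q(w,S_0^+)>R$, and $\mathcal B_2(w,\q)$ to be empty if $\deg_\q(w,S_1)>R'$. We also let $\mathcal B_i(w,\q)$ be empty for $w\notin S_i$.

The key observation is that in a good square, with $w=x[\beta]$, the vertex $x_\q$ lies in both $\mathcal B_1(w,\q)$ and $\mathcal B_2(z,\q)$. Indeed $w[x_\q]=x$ and $z[x_\q]=x[\alpha]$. For a $\p$-neighbour $z$ of $w$ put
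\begin{align*}
b(w,z)=\frac1{|\mathcal P|}\sum_{\q\neq\p}|\mathcal B_1(w,\q)\cap\mathcal B_2(z,\q)|.
\end{align*}
Let $\mathbb E$ denote the average over $\p\in\mathcal P$ and over the $\p$-neighbours $z$ of $w$. The measure on pairs of $\q$-neighbours is symmetric, so we may count the good squares starting from $w$. This gives $\int_{S_1}\mathbb E\,b\,\mathrm d\mu\geq3\varrho P\sigma$. As $\mu(S_1)\lesssim P\sigma$, H\"older's inequality yields
\begin{align*}
\int_{S_1}\mathbb E\,b(w,z)^J\,\mathrm d\mu(w)\gtrsim P\sigma.
\end{align*}
We expand the power as an average over $(\q_1,\dots,\q_J)$. The tuples with a repeated prime contribute at most $J^2R^J|\mathcal P|^{-1}\mu(S_1)$, which is negligible. So we can fix distinct $\q_1,\dots,\q_J$ whose term is $\gtrsim P\sigma$. Let $\mathcal P'$ be the set of the other primes in $\mathcal P$.

Let $\tilde X$ be the quotient by $G(K)$ of the set of tuples $(w,\beta_1,\dots,\beta_J)$, where $w\in\mathcal H$ and $\beta_r$ is adjacent to $w_{\q_r}$. This is the covering of level $\q_1\cdots\q_J$. We give it the measure $\tilde\mu$ which is $\mu$ times the counting measure on the fibres. For $\p\in\mathcal P'$ the operator $M_\p$ acts on $L^2(\tilde X)$, with the $\beta_r$ left unchanged, and it is self-adjoint. Put
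\begin{align*}
A_i=\{(w,\beta_1,\dots,\beta_J):\beta_r\in\mathcal B_i(w,\q_r)\text{ for all }r\}\qquad(i=1,2).
\end{align*}
Let $L_\p f=1_{A_2}M_\p(1_{A_1}f)$, and let $L$ be the average of the $L_\p$ over $\mathcal P'$. The fibres of $A_1$ and $A_2$ have at most $R^J$ and $R'^J$ elements. So we have shown that
\begin{align}\label{lift}
\tilde\mu(A_1)\lesssim P\sigma,\qquad\tilde\mu(A_2)\lesssim P^2\sigma,\qquad\langle L1_{A_1},1_{A_2}\rangle\gtrsim P\sigma.
\end{align}
We also have
\begin{align}\label{norm}
\|L_\p\|\lesssim P^{-1/2}.
\end{align}
To see this, let $f^\flat(w)$ be the $\ell^2$-norm of $f$ on the fibre above $w$. Minkowski's inequality gives $(M_\p f)^\flat\leq M_\p f^\flat$, and we apply \eqref{mix} on the small set $S_1$.

\section{Applying the pigeonhole principle followed by the product formula}

From \eqref{lift} and Cauchy's inequality we get $\|L1_{A_1}\|^2\gtrsim\sigma\gtrsim P^{-1}\tilde\mu(A_1)$. The spectral theorem and H\"older's inequality then give
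\begin{align*}
\langle(L^*L)^k1_{A_1},1_{A_1}\rangle\gtrsim P^{-k}\tilde\mu(A_1).
\end{align*}
We expand this as an average over $(\p_1,\dots,\p_{2k})\in\mathcal P'^{\,2k}$. By \eqref{norm} the tuples with a repeated prime contribute $\lesssim|\mathcal P|^{-1}P^{-k}\tilde\mu(A_1)$, which is negligible. So there are distinct primes $\p_1,\dots,\p_{2k}\in\mathcal P'$ and a point $\tilde x=(x,\beta_1,\dots,\beta_J)\in A_1$ with
\begin{align*}
\left(L^*_{\p_1}L_{\p_2}\cdots L^*_{\p_{2k-1}}L_{\p_{2k}}1_{A_1}\right)(\tilde x)\gtrsim P^{-k}.
\end{align*}
In other words there are $\gtrsim P^k$ walks from $\tilde x$, with successive steps at $\p_1,\dots,\p_{2k}$, which alternate between $A_1$ and $A_2$. We fix a representative of $\tilde x$ and regard these walks in $\mathcal H$. Each walk is determined by its end point.

By \eqref{cover}, every point of $A_1$ has a representative $(w,\beta'_1,\dots,\beta'_J)$ with $w$ in one of $O(D^{20})$ fixed balls of radius $1$. For a given ball there are at most $R^J$ possible tuples $(\beta'_r)$. Indeed, let $w_0$ be one point of the ball which occurs in this way. If $(w,(\beta'_r))$ is any other occurrence, then $w[\beta_r']\in S_0$, and so $w_0[\beta'_r]\in S_0^+$. But $\deg_{\q_r}(w_0,S_0^+)\leq R$.

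So there is a set $\mathcal W$ of walks whose end points belong to the same ball and the same tuple, with $|\mathcal W|\gtrsim D^{-20}P^k$. As $D^{22}\leq P^\ell$, we have
\begin{align}\label{many}
|\mathcal W|\geq P^{k-\ell+1}.
\end{align}
Fix the end point $x'$ of one walk in $\mathcal W$. For the end point $x''$ of each walk in $\mathcal W$ we can choose $\gamma\in G(K)$ with
\begin{align*}
\gamma x'\in U(x'',2),\qquad\gamma\beta_r=\beta_r\quad(1\leq r\leq J).
\end{align*}
Different walks give different $\gamma$. Let $\Gamma$ be the set of these elements. Each $\gamma\in\Gamma$ moves $x_\infty$ and the vertices $x_{\p_1},\dots,x_{\p_{2k}}$ by at most $2$, and it fixes all the other coordinates of $x$.\\

Lift the elements of $\Gamma$ to $GL(2,K)$. We claim that the unital $K$-algebra which they generate is not the full matrix algebra. For dimension reasons it is spanned by the products of at most three lifts. Let $g_1,\dots,g_4$ be such products, and put
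\begin{align*}
\Delta=\frac{\det(g_1,g_2,g_3,g_4)^2}{\det g_1\det g_2\det g_3\det g_4}\in K,
\end{align*}
where the determinant in the numerator is that of four vectors in $K^4$. This number is unchanged when we scale the $g_i$ or conjugate them simultaneously, over any completion of $K$. So at a place $v$ we may assume that $x_v$ is the standard base point. At the infinite places we get $|\Delta|_v\ll1$.

At a finite place we scale each $g_i$ to a primitive integral matrix. The valuation of $\det g_i$ is then the distance by which $g_i$ moves $x_v$. Hence the normalized absolute value of $\Delta$ is at most $\Nm\p_i^{24}$ at $\p_i$, and at most $1$ at the other primes. At $\q_r$ the $g_i$ have unit determinant, and their reductions preserve a common line. So the absolute value there is at most $\Nm\q_r^{-2}$. Altogether
\begin{align*}
\prod_v|\Delta|_v\ll P^{48k-2J},
\end{align*}
and the product formula forces $\Delta=0$. This proves the claim. A proper subalgebra of the $2\times2$ matrices is either a quadratic field or preserves a line in $K^2$. We take these cases in turn.\\

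Suppose that the algebra is a quadratic field. Then $\gamma$ is determined by the quotient $g/\bar g$ of a lift by its conjugate, which is the ratio of the eigenvalues of $g$. This ratio is a unit away from the $\p_i$. It has bounded valuations above the $\p_i$, and its archimedean absolute values are $\asymp1$. So it generates one of $O(1)$ ideals. Two ratios which generate the same ideal differ by a unit of degree at most $2d$ with bounded conjugates, and there are $O(1)$ such units. Hence $|\Gamma|\ll1$, contrary to \eqref{many}.

Suppose that the algebra preserves a line. After changing the representative of $\tilde x$ we may assume that $\Gamma\subset B(K)$. Write $x=n(u)a(t)\mathbf K$. Then $|t|<1$, because $x\in S_1\subset X_1$. A walk with $j$ steps down ends at a point with $y\asymp|t|P^{2k-2j}$. As $y(x'')\asymp y(\gamma x')=y(x')$, the number $j$ is the same for all walks in $\mathcal W$. There are $O(1)$ patterns of steps up and down. We fix a pattern and count the walks in $\mathcal W$ which have it, in two ways.

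First we count the elements $\gamma=n(\cdot)a(\alpha)$. The pattern determines the ideal generated by $\alpha$, and $|\alpha|_v\asymp1$ at infinity. So there are $O(1)$ values of $\alpha$. If $\gamma_1$ and $\gamma_2$ have the same $\alpha$, then $\gamma_2\gamma_1^{-1}=n(b)$ with $b\in K$. This element moves $x_\infty$ by at most $4$, and it takes the finite coordinates of one end point to those of the other. If the step at $\p_i$ is up, then $n(b)$ fixes the upper neighbour of $x_{\p_i}$, and so $|b/t|_{\p_i}\leq\Nm\p_i$. If the step is down, then $n(b)$ takes one lower neighbour of $x_{\p_i}$ to another, and so it fixes $x_{\p_i}$. It also fixes $x_\p$ at all the remaining primes. In the last two cases $|b/t|_\p\leq1$. By \eqref{box} there are $O(1+|t|P^{2k-j})$ values of $b$. Hence
\begin{align}\label{first}
|\mathcal W|\ll P^{2k-j}.
\end{align}

Next we count the walks directly. A step up is forced, and a step down has $O(P)$ possibilities. Divide the steps down into $\lfloor j/\ell\rfloor$ consecutive blocks of $\ell$ steps and a remainder. Suppose that the walk is known up to the beginning of a block. Its position after the block is a $\cc$-neighbour of a known point, namely the point reached by making only the intervening steps up. Here $\cc$ is the product of the $\ell$ primes of the block. This position must lie in $S_1\cup S_2$, so by \eqref{thin2} there are $\lesssim P^{\ell-1}$ choices for the block. Hence
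\begin{align}\label{second}
|\mathcal W|\lesssim P^{j-\lfloor j/\ell\rfloor}.
\end{align}

Comparing \eqref{first} with \eqref{many} we get $j\leq k+\ell$. As $k=3\ell^2$, the exponent in \eqref{second} is then at most $k-2\ell-1$. This contradicts \eqref{many}. So \eqref{moment} holds for all large $D$. There are only finitely many fields of bounded discriminant, and therefore $\mathcal M\ll D^{1-\theta}$ for every field of degree $d$ which satisfies $\mathrm R(\theta)$.\\

It remains to deduce the theorems. Write $|\zeta_K(\frac12+i\tau)|=VD^{1/4}$. By the convexity bound and Cauchy's formula, the derivative of $\zeta_K$ is $O_\tau(D^{1/4+\eps})$ on the critical line within distance $1$ of this point. So $|\zeta_K|\geq\frac12VD^{1/4}$ on an interval of length $\gg_\tau VD^{-\eps}$. Allowing for the double zero of the weight, we get
\begin{align*}
V^7D^{1-3\eps}\ll_\tau\mathcal M\ll D^{1-\theta}.
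\end{align*}
This gives Theorem~\ref{thm1}.

The function $\exp(-\frac14\log^2u)$ has Mellin transform $2\sqrt\pi e^{s^2}$. Moving the contour to the critical line, we find that the sum in Theorem~\ref{thm2} equals $2e\sqrt\pi\,\kappa x$ with an error
\begin{align*}
\ll x^{1/2}\int_{\mathbb R}|\zeta_K(\tfrac12+i\tau)|e^{-\tau^2}\mathrm d\tau\leq x^{1/2}\mathcal M^{1/4}\Bigl(\int_{\mathbb R}|\tau|^{-2/3}e^{-2\tau^2/3}\mathrm d\tau\Bigr)^{3/4}\ll x^{1/2}D^{1/4-\theta/4}.
\end{align*}
This gives Theorem~\ref{thm2}.

\begin{thebibliography}{99}

\bibitem{BST} M. Bhargava; A. Shankar; T. Taniguchi; F. Thorne; J. Tsimerman; Y. Zhao: Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves. J. Amer. Math. Soc. \textbf{33} (2020), 1087--1099.

\bibitem{BB} V. Blomer; F. Brumley: On the Ramanujan conjecture over number fields. Annals of Math. \textbf{174} (2011), 581--605.

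\bibitem{BHM} V. Blomer; G. Harcos; P. Michel: Bounds for modular $L$-functions in the level aspect. Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 697--740.

\bibitem{BoL} J. Bourgain; E. Lindenstrauss: Entropy of quantum limits. Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem{BrL} S. Brooks; E. Lindenstrauss: Non-localization of eigenfunctions on large regular graphs. Israel J. Math. \textbf{193} (2013), 1--14.

\bibitem{Bu} D.A. Burgess: On character sums and $L$-series. II. Proc. London Math. Soc. \textbf{13} (1963), 524--536.

\bibitem{DFI1} W. Duke; J.B. Friedlander; H. Iwaniec: Bounds for automorphic $L$-functions. Invent. Math. \textbf{112} (1993), 1--8.

\bibitem{DFI2} W. Duke; J.B. Friedlander; H. Iwaniec: Class group $L$-functions. Duke Math. J. \textbf{79} (1995), 1--56.

\bibitem{DFI3} W. Duke; J.B. Friedlander; H. Iwaniec: The subconvexity problem for Artin $L$-functions. Invent. Math. \textbf{149} (2002), 489--577.

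\bibitem{ELMV} M. Einsiedler; E. Lindenstrauss; P. Michel; A. Venkatesh: Distribution of periodic torus orbits and Duke's theorem for cubic fields. Annals of Math. \textbf{173} (2011), 815--885.

\bibitem{GJ} S. Gelbart; H. Jacquet: Forms of $GL(2)$ from the analytic point of view. Proc. Sympos. Pure Math. \textbf{33}, Part 1 (1979), 213--251.

\bibitem{LTZ} R.J. Lemke Oliver; J. Thorner; A. Zaman: An approximate form of Artin's holomorphy conjecture and non-vanishing of Artin $L$-functions. arXiv:2012.14422

\bibitem{MV} P. Michel; A. Venkatesh: The subconvexity problem for $GL_2$. Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

\bibitem{OA} OpenAI: Equidistribution of prime-degree torus packets with arbitrary local type. Preprint (2026), github.com/openai/math

\bibitem{SV} L. Silberman; A. Venkatesh: Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras. arXiv:1606.02267

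\bibitem{So} K. Soundararajan: Weak subconvexity for central values of $L$-functions. Annals of Math. \textbf{172} (2010), 1469--1498.

\bibitem{Za} D. Zagier: The Rankin--Selberg method for automorphic functions which are not of rapid decay. J. Fac. Sci. Univ. Tokyo \textbf{28} (1981), 415--437.

\end{thebibliography}
\end{document}
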